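# Gaussian fluctuations and hyperuniformity of the critical directed exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the directed exclusion process (DEP) at density $1/2$, where its flux has an inflection point. On $\mathbb Z$, the density field and the height function converge to the Edwards–Wilkinson equation after a logarithmic correction of the diffusive time scale. On the half-line, the stationary number of particles in $[1,L]$ is asymptotically Gaussian, with variance $c_*L^{1/2}(\log L)^{1/4}$ for an explicit constant $c_*$. The proof combines local correctors, a flow equation for the effective diffusivity, and the monotonicity of the height function.

## 1. Introduction

The directed exclusion process is the particle system on $\{0,1\}^{\mathbb Z}$ in which each of the local transitions
$$10\to01,\qquad 01\to10,\qquad 110\to011,\qquad 001\to100$$
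takes place at rate one. It is a finite-range relative of the Toom interface [DLSS91]. Saada, Sau and Shapira [SSS26] proved that its Euler limit is the conservation law with flux $2\rho(1-\rho)(2\rho-1)$. At $\rho=1/2$ this flux vanishes, has slope one, and has an inflection point. They stated two conjectures on the fluctuations at this density. We prove the first, and we prove the second after a necessary correction.

### 1.1. Fluctuations at criticality

At an inflection point the leading nonlinearity is cubic, and it is marginal in dimension one. Mode-coupling and renormalization arguments predict a diffusivity of order $\sqrt{\log t}$ [BKS85, DS92, PBMH92]. Quastel and Valkó [QV13] bounded the Laplace transform of the diffusivity of such lattice gases between $c\log\log\lambda^{-1}$ and $C\log\lambda^{-1}$, and left the fluctuation limit open.

Scaling limits at a marginal point are known for some two-dimensional models: a diffusion in a random incompressible flow [ABK24], stochastic Burgers equations [CMT25, CKM26], and the asymmetric exclusion process [Mou26], whose $(\log t)^{2/3}$ law goes back to [Yau04]. The last three limit theorems use an explicit ansatz for the resolvent of the quadratic Burgers equation.

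Theorem 3.1 gives the scaling limit in the one-dimensional cubic class. It proves [SSS26, Conjecture 1.1], identifies the coefficients, and also covers the height function.

### 1.2. Dynamics with boundary

With a closed boundary at the origin, the system is expected to select the density $1/2$ and to be hyperuniform: the number of particles in $[1,L]$ should have variance of order $L^{1/2}(\log L)^{1/4}$. The prediction goes back to the work on the anchored Toom interface [DLSS91, DS92, PBMH92]. The corresponding linear equation is studied in [SW23].

Theorem 3.2 proves this law for DEP, with its constant and with a Gaussian limit. The stationary measure on the half-line is not explicit, and the theorem applies to every stationary measure in which particles and holes have positive lower density. Corollary 3.3 gives the corrected form of [SSS26, Conjecture 1.2].

### 1.3. Method

We use no ansatz. We solve the fluctuation–dissipation equation exactly among polynomials of bounded diameter, and truncate the solution to obtain local correctors at all smaller scales. Only the two extreme points of a monomial affect its diameter, so the truncation error can be bounded uniformly in the degree. Testing the equation against a corrected cubic polynomial then shows that the diffusivity $D_N$ at length $N$ satisfies
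$$\frac{d D_N^2}{d\log N}\approx\frac{2\sqrt3}{\pi}.$$
The half-line is treated by comparing its height function with conditioned stationary heights, in nested tubes around a characteristic.

Several ideas come from earlier work. Local correctors and convex combinations of them are used in [Var95, LY97], and scale-by-scale flows of the diffusivity in [ABK24, CMT25]. Our short-time estimate is the Itô trick of [GJ13]; its insufficiency for tightness on superdiffusive scales is discussed in [Mou26]. Conditioning a stationary height to follow a given profile is inspired by [QS23]. The view of an anchored boundary as a flat initial condition appears in [BFLS14, SW23].

### Organization of the paper

Section 2 sets up the model and Section 3 states the results. Section 4 constructs the correctors, and Section 5 computes their diffusivity. The limit theorems on the line and on the half-line are proved in Sections 6 and 7.

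## 2. Model and first properties

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ independent of all scale parameters. We fix a smooth nonincreasing function $\theta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

### 2.1. Model

Let $\sigma_x=2\eta(x)-1$ and $\nabla_{x,y}F(\eta)=F(\eta^{x,y})-F(\eta)$, where $\eta^{x,y}$ has the values at $x$ and $y$ exchanged. The generator is
$$\mathcal L=\sum_x\big(\nabla_{x,x+1}+\mathbb 1_{\{\sigma_x=\sigma_{x+1}\}}\nabla_{x,x+2}\big),$$
with semigroup $P_t$. On the half-line the sum is restricted to $x\ge1$. Both dynamics are invariant under $\sigma\mapsto-\sigma$. On $\mathbb Z$, the product measure with spin mean $m$ is stationary and carries the spin current $m-m^3$ [SSS26, Sections 2–3]. We write $\nu$ for the product measure with $m=0$.

The *height function* satisfies $H_t(x)-H_t(x-1)=\sigma_x(t)$. The value $H_t(x)$ decreases by $2$ when a particle crosses the bond $(x,x+1)$ to the right, and increases by $2$ when one crosses it to the left. We interpolate linearly, and take $H_0(0)=0$ unless stated otherwise. On the half-line the height is $H^+_t(x)=\sum_{y=1}^x\sigma_y(t)$.

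### 2.2. Monotonicity

We use the graphical construction of [SSS26, Section 4]. Each site $x$ carries two Poisson clocks of rate one. The first applies $10\to01$ or $110\to011$ to the sites starting at $x$, when possible. The second does the same with $01\to10$ and $001\to100$. All heights that we compare satisfy $H(x)\equiv x \pmod 2$. The following is a local version of the macroscopic stability proved in [SSS26].

**Lemma 2.1.** *A ring at $x$ can change the height only at $x$ and $x+1$. It preserves the inequality $H\le H'$ on $\{x-1,\dots,x+2\}$.*

*Proof.* By symmetry, consider the first clock, which lowers heights by $2$. It suffices to show that if $H'$ is lowered at a site $y$ with $H(y)=H'(y)$, then so is $H$. If $y=x$, then $H(x-1)\le H(x)-1$ and $H(x+2)\le H(x)$. So $H$ has the pattern $10$ or $110$, and is lowered at $x$. If $y=x+1$, then $H'$ has the pattern $110$, and the inequality forces the same pattern for $H$. ∎

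Thus two heights using the same clocks in a space-time region are ordered there as soon as they are ordered near its boundary. Moreover, there is $v_0$ such that, with probability tending to one as $T\to\infty$, a violation of the order travels at most a distance $v_0T$ in time $T$. We call this *finite propagation*.

### 2.3. The generator on monomials

The monomials $\sigma_B=\prod_{x\in B}\sigma_x$, with $B\subset\mathbb Z$ finite, are an orthonormal basis of $L^2(\nu)$. We identify $F=\sum_BF(B)\sigma_B$ with its coefficients. We have $\mathcal L=\mathcal S+\mathcal A$, where
$$\mathcal S=\sum_x\big(\nabla_{x,x+1}+\tfrac12\nabla_{x,x+2}\big),\qquad \mathcal A=\tfrac12\sum_x\sigma_x\sigma_{x+1}\nabla_{x,x+2}.$$
The operator $\mathcal S$ moves the points of $B$ as a symmetric exclusion process. Now let $0$ and $1$ denote the indicator $n_y=\mathbb 1_{\{y\in B\}}$. Expanding $\mathcal A\sigma_B$ and collecting terms gives $\mathcal A=\mathcal A_++\mathcal A_0+\mathcal A_-$, where:

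- $\mathcal A_+$ replaces a pattern $100$ by $111$ with coefficient $\frac12$, and $001$ by $111$ with coefficient $-\frac12$;
- $\mathcal A_-=-\mathcal A_+^*$ replaces $111$ by $001$ with coefficient $\frac12$, and by $100$ with coefficient $-\frac12$;
- $\mathcal A_0$ moves a point from $y$ to an empty site $y+1$ with coefficient $\frac12(n_{y-1}+n_{y+2}-1)$, and from $y+1$ to an empty site $y$ with the opposite coefficient.

So $\mathcal A$ is antisymmetric, and spatial reflection conjugates $\mathcal L$ to $\mathcal L^*$. Let $\mathbf 1_n$ be the indicator of the sets with $n$ points. By telescoping, each of $\mathcal S,\mathcal A_+,\mathcal A_0,\mathcal A_-$ annihilates $\mathbf 1_n$.

A *hop* moves one point of $B$ to an empty neighbouring site. The Dirichlet form $\mathcal E(F)=\langle F,-\mathcal LF\rangle$ is comparable to the sum over all hops of the squared increments of $F$, uniformly in the degree. We set
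$$\|F\|_N^2=\mathcal E(F)+N^{-2}\|F\|^2 .$$

Let $\mathcal H$ be the space of finitely supported functions of sets of odd cardinality at least $3$, taken *modulo translations*, with the $\ell^2$ product. The rules above define $\mathcal L$ and $\mathcal E$ on $\mathcal H$; the two terms that produce a single point cancel. Let $w\in\mathcal H$ be the indicator of the class of $\{0,1,2\}$. To $\psi\in\mathcal H$ we associate the local functions $\psi_x=\sum_{\min\Lambda=x}\psi(\Lambda)\sigma_\Lambda$.

### 2.4. Trace inequalities

For $B=\{x_1<\dots<x_n\}$, let $g_i=x_{i+1}-x_i$ be its gaps and $d=x_n-x_1$ its diameter.

**Lemma 2.2.** *Let $v$ be a local function or an element of $\mathcal H$, and let $1\le R\le N$. With constants depending only on $i$,*
$$\|v\,\mathbb 1_{\{g_i\le R\}}\|^2\lesssim RN\,\|v\|_N^2,\tag{2.1}$$
$$\|v\,\mathbb 1_{\{g_i,g_{i+1}\le R\}}\|^2\lesssim R^2\log(2N/R)\,\|v\|_N^2,\tag{2.2}$$
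$$\|v/(g_i+g_{i+1}+g_{i+2})\|^2\lesssim\mathcal E(v).\tag{2.3}$$
*Sets with too few points are omitted on the left. The same bounds hold for gaps counted from the right. If $v\in\mathcal H$ is supported in $\{d\le R\}$, then $\|v\|_R^2\lesssim\mathcal E(v)$.*

*Proof.* Moving $x_1,\dots,x_i$ one step to the left, in this order, takes $i$ hops. It increases $g_i$ by one and fixes $x_n$ and the other gaps. Hence the squared discrete derivative in $g_i$ has sum at most $C_i\,\mathcal E(v)$. Freeze all coordinates except one, two or three gaps. The bounds are then the classical Sobolev inequalities on $\mathbb N$ and $\mathbb N^2$, and Hardy's inequality on $\mathbb N^3$. The last claim is Poincaré's inequality in $g_1$. ∎

## 3. Scaling limits

Set
$$D=3^{1/4}\pi^{-1/2},\qquad c_*=\sqrt{D/(8\pi)}\approx0.172 .$$
Let $\mathcal W$ be a space-time white noise. Let $s_\varepsilon(t)\ge1$ be the solution $s$ of $t=\varepsilon^2s\sqrt{\log s}$, and define
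$$\mathcal Y^\varepsilon_t(f)=\varepsilon^{1/2}\sum_{x\in\mathbb Z}f\big(\varepsilon x-\varepsilon s_\varepsilon(t)\big)\big(\eta_{s_\varepsilon(t)}(x)-\tfrac12\big).$$

**Theorem 3.1 (Fluctuations at criticality).** *Start DEP on $\mathbb Z$ from $\nu$. As $\varepsilon\to0$, the field $\mathcal Y^\varepsilon$ converges in law, in the Skorokhod space of $\mathcal S'(\mathbb R)$-valued paths on any bounded time interval, to the stationary solution of*
$$\partial_t\mathcal Y=\partial_x\big(D\,\partial_x\mathcal Y+\sqrt{D/2}\;\mathcal W\big).$$
*Moreover, $\varepsilon^{1/2}H_{s_\varepsilon(t)}(s_\varepsilon(t)+y/\varepsilon)$ converges in law, locally uniformly in $(t,y)$, to the solution of $\partial_tZ=D\,\partial_y^2Z+\sqrt{2D}\,\mathcal W$ started from a two-sided standard Brownian motion.*

A measure on half-line configurations is *nondegenerate* if $\limsup_{x\to\infty}|H^+(x)|/x<1$ almost surely. This means that particles and holes both have positive lower density. Let $p_t(y)=(4\pi t)^{-1/2}e^{-y^2/4t}$.

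**Theorem 3.2 (Hyperuniformity).** *DEP on the half-line has a nondegenerate stationary measure. Let $\mu$ be any such measure, and put $N_L=(DL)^{1/2}(\log L)^{1/4}$. Under $\mu$, as $L\to\infty$, the field*
$$N_L^{-1/2}\,H^+(xL+yN_L),\qquad x>0,\ y\in\mathbb R,$$
*converges in finite-dimensional distributions, together with its first and second moments, to the centred Gaussian field with covariance*
$$\mathbb 1_{\{x=x'\}}\;2\int_0^xp_{2s}(y-y')\,ds .$$
*In particular, the number $\mathcal N_L$ of particles in $[1,L]$ satisfies*
$$\operatorname{Var}_\mu(\mathcal N_L)\sim c_*L^{1/2}(\log L)^{1/4},$$
*and $(\mathcal N_L-L/2)/\operatorname{Var}_\mu(\mathcal N_L)^{1/2}$ converges to a standard Gaussian.*

**Corollary 3.3.** *Let $f:[0,\infty)\to\mathbb R$ be piecewise $C^1$ with bounded support, and let $[f](x)$ be its jump at $x$. Under $\mu$,*
$$\varepsilon^{1/4}|\log\varepsilon|^{-1/8}\sum_{x\ge1}f(\varepsilon x)\big(\eta(x)-\tfrac12\big)$$
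*converges in law to a centred Gaussian variable of variance $c_*\sum_{x>0}\sqrt x\,[f](x)^2$.*

**Remark 3.4.** Conjecture 1.2 of [SSS26] has this normalization, and needs two adjustments. First, the limit is nontrivial only for test functions with jumps. Second, it does not suffice to exclude the empty and the full configuration: a single particle drifts to the left, and so has a stationary law.

We do not prove that $\mu$ is unique. We also do not decide whether a degenerate stationary measure can have infinitely many particles and infinitely many holes.

## 4. Local correctors: definition and properties

### 4.1. The edge of a cluster

Let $\mathcal L^{(k)}$, $|k|\le2$, be the operator on $\mathcal H$ made of the transitions that displace the minimum of a set by $k$. For $k\ne0$ it has boundedly many entries in each row and column, so it is bounded. Put $Q=\sum_kk\mathcal L^{(k)}$, and define $Q'$ in the same way from the maximum.

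**Lemma 4.1.** *If $f,g\in\mathcal H$ are supported in $\{d\le R\}$, then*
$$|\langle g,(Q+1)f\rangle|+|\langle g,(Q'+1)f\rangle|\lesssim R\sqrt{\log(2R)}\;\mathcal E(f)^{1/2}\mathcal E(g)^{1/2}.$$

*Proof.* We treat $Q$; the argument for $Q'$ is the same. A transition of $\mathcal A_+$ that changes the minimum produces a set with $g_1=g_2=1$. These transitions contribute at most $\|f\|\,\|g\mathbb 1_{\{g_1=g_2=1\}}\|$, which is bounded by Lemma 2.2. The transitions of $\mathcal A_-$ are symmetric to these.

Let $Q_0$ be the remaining, degree-preserving part of $Q$. On a set with $g_1\ge6$, the value of $(Q_0+1)f$ is a linear combination of values of $f$ in which only $g_1$ changes, by at most $2$. The coefficients sum to zero: $\mathcal S$ contributes $0$, and $\mathcal A_0$ contributes $-\frac12-\frac12$. These sets therefore give at most $C\mathcal E(f)^{1/2}\|g\|$. The other sets give at most $C\|f\mathbb 1_{\{g_1\le7\}}\|\,\|g\mathbb 1_{\{g_1\le5\}}\|$, and we apply (2.1) to both factors. ∎

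### 4.2. Construction

For $j\ge10$, let $\Sigma_j=\{2^{j-5}\le d\le2^{j+5}\}$. Let $c_j(f)$ be the average of $f$ over the classes of three-point sets in $\Sigma_j$, and put
$$e_j(f)=\mathcal E_{\Sigma_j}(f)+4^{-j}\big\|(f-c_j(f)\mathbf 1_3)\mathbb 1_{\Sigma_j}\big\|^2 .$$
Here $\mathcal E_{\Sigma_j}$ is the sum of the squared increments over hops inside $\Sigma_j$. Poincaré's inequality in the two gaps of a three-point set, and (2.3) for larger sets, give
$$\sum_je_j(f)\lesssim\mathcal E(f),\qquad |c_j(f)-c_{j+1}(f)|^2\lesssim e_j(f)+e_{j+1}(f).\tag{4.1}$$
Let $\pi_jf$ be $f-c_j(f)\mathbf 1_3$ multiplied by a fixed smooth function of $d/2^j$, equal to $1$ on $[1/4,8]$ and supported in $[1/8,16]$. At most four hops of a given set change its diameter. Hence $\mathcal E(\pi_jf)\lesssim e_j(f)$, uniformly in the degree.

Fix a large integer $\ell$. The form $\langle f,-\mathcal Lf\rangle$ is positive definite on the finite-dimensional space of $f\in\mathcal H$ supported in $\{d\le2^\ell\}$. So this space contains a unique $u$ with
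$$\mathcal Lu+w=0\quad\text{on }\{d\le2^\ell\}.\tag{4.2}$$
Put $\Gamma=\mathcal E(u)=\langle w,u\rangle$, and write $c_j=c_j(u)$ and $e_j=e_j(u)$. By (2.2), $\Gamma^2\lesssim\ell\,\Gamma$. Together with (4.1), this yields
$$0<\Gamma\lesssim\ell,\qquad\sum_je_j\lesssim\Gamma,\qquad|\Gamma-c_j|\lesssim\sqrt{j\Gamma}.\tag{4.3}$$

Let $J\subset[10,\ell-10]$ be an interval of $h$ integers, and let $\theta_j=\theta(d/2^j)$. The *corrector* associated with $J$, its *residual* and its *diffusivity* are
$$\chi=\frac1h\sum_{j\in J}\theta_j\,(u-c_j\mathbf 1_3),\qquad r=\mathcal L\chi+w,\qquad D_\chi=\langle w,\chi\rangle=\Gamma-\frac1h\sum_{j\in J}c_j .$$

**Lemma 4.2.** *We have $\mathcal E(\chi)+|D_\chi|\lesssim\ell$. For every $V\in\mathcal H$,*
$$|\langle r,V\rangle|\lesssim\max_{j\in J}|c_j(V)|+\frac{\sqrt\ell}{h}\Big(\sum_{j\in J}e_j\Big)^{1/2}\Big(\sum_{j\in J}e_j(V)\Big)^{1/2}.\tag{4.4}$$

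*Proof.* Each term of $\chi$ has energy $\lesssim\Gamma+e_j$. With (4.3), this gives the first claim.

By (4.2) and $\mathcal L\mathbf 1_3=0$, the residual $r$ is the average of
$$r^j=\mathcal L\big(\theta_j(u-c_j\mathbf 1_3)\big)+w=[\mathcal L,\theta_j]\,\pi_ju .$$
The first expression and $\mathcal L^*\mathbf 1_3=0$ give $\langle r^j,\mathbf 1_3\rangle=1$. The second shows that $r^j$ is supported in $\{2^j-2\le d\le2^{j+1}+2\}$. Therefore
$$\langle r^j,V\rangle=c_j(V)+\langle[\mathcal L,\theta_j]\,\pi_ju,\pi_jV\rangle .$$
The diameter is the maximum minus the minimum. So Taylor's formula gives
$$[\mathcal L,\theta_j]=2^{-j}\theta'(d/2^j)\big((Q+1)-(Q'+1)\big)+O(4^{-j}),$$
with the remainder in operator norm. Lemma 4.1 now shows that $|\langle r^j,V\rangle-c_j(V)|\lesssim\sqrt{\ell\,e_j\,e_j(V)}$. Average over $j$ and apply Cauchy–Schwarz. ∎

### 4.3. Two-scale expansion

Let $2^s\le N<2^{s+1}$ with $s\le\ell-10$, and let $h\ge\log\ell$. Take for $J$ the $h$ integers ending at $b=s-\lceil20\log_2\ell\rceil$, and assume $\min J\ge10$. Put
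$$R=2^{b+1}\le2N\ell^{-20},\qquad M=N\ell^{-2},\qquad\Theta_s^2=h+\frac{\ell}{h^2}\sum_{j\in J}e_j .$$
Then $\chi$ is supported in $\{d\le R\}$, and $\|\chi\|\lesssim R\sqrt\ell$.

Let $f$ be a symmetric Schwartz function on $\mathbb R^n$. Write $\partial f=\sum_i\partial_if$ and $f_N=N^{-n/2}f(\cdot/N)$, and let $If=\sum_{|B|=n}f_N(B)\sigma_B$. For $\psi\in\mathcal H$ and a kernel $\alpha(x,B)$, with $|B|=n-1$, set
$$\{\alpha,\psi\}=\sum_{x,B}\alpha(x,B)\,\psi_x\,\sigma_B .$$
Define
$$\zeta=\prod_{i<j}\big(1-\theta(|x_i-x_j|/M)\big),\qquad a=\zeta\,\partial_1f_N,\qquad\Psi f=\{a,\chi\},\qquad\tilde If=If-\Psi f .$$

**Proposition 4.3.** *We have $\|\Psi f\|\lesssim\ell^{-19}$. For every local function $v$,*
$$\big|\big\langle v,\ \mathcal L\tilde If-N^{-1}\tilde I\partial f-D_\chi N^{-2}I\Delta f\big\rangle\big|\lesssim N^{-1}\Theta_s\|v\|_N .\tag{4.5}$$
*The constants are uniform over $f$ in a bounded set of Schwartz functions, and over its translates along $(1,\dots,1)$.*

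*Proof.* The uniformity over translates follows from the translation invariance of the dynamics. Write $F\approx G$ if $|\langle v,F-G\rangle|\lesssim N^{-1}\|v\|_N$ for all $v$. By Lemma 2.2, $F\approx0$ in each of the following cases, where the gaps involved have bounded index from the left or from the right:

- **(a)** $\|F\|\lesssim N^{-2}$;
- **(b)** $F$ is supported on sets with a gap at most $R'$, and $\|F\|\lesssim N^{-3/2}R'^{-1/2}$;
- **(c)** $F$ is supported on sets with two consecutive unit gaps, and $\|F\|\lesssim N^{-1}\ell^{-1/2}$.

We say that a kernel is $O(\delta)$ if it is bounded by $C\delta N^{-n/2}(1+|x|/N)^{-2n}$. Its norm is then $\lesssim\delta$. Its restriction to the sets with a gap at most $R'$ has norm $\lesssim\delta\sqrt{R'/N}$. The $k$-th derivatives of $a$ are $O(N^{-1}M^{-k})$.

In all the sums below, the points of $B$ lie outside the interval spanned by the cluster of $\psi_x$. A given set has at most $n$ decompositions of this kind, so $\|\{\alpha,\psi\}\|\lesssim\|\alpha\|\,\|\psi\|$. In particular, $\|\Psi f\|\lesssim R\sqrt\ell/N\lesssim\ell^{-19}$.

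*Step 1: the action on $If$.* We have $\mathcal SIf\approx0$, since $\mathcal E(If)\lesssim N^{-2}$.

Next, $\langle v,\mathcal A_-If\rangle=-\langle\mathcal A_+v,If\rangle$, and only the part of $v$ of degree $n-2$ matters. For that part, $\|\mathcal A_+v\|\lesssim\mathcal E(v)^{1/2}$. Moreover $\mathcal A_+v$ is supported on sets with two unit gaps, where $If$ has norm $\lesssim N^{-1}$. So $\mathcal A_-If\approx0$.

The kernel of $\mathcal A_0If-N^{-1}I\partial f$ is $O(N^{-3})$ when all gaps exceed $3$. It is $O(N^{-1})$ everywhere, because $\mathcal A_0\mathbf 1_n=0$. So this term is $\approx0$, by (a) and (b).

Finally,
$$\mathcal A_+If=\tfrac12\sum_{x,B}\big(f_N(x,B)-f_N(x+2,B)\big)\,w_x\sigma_B,$$
where $B$ avoids $\{x,x+1,x+2\}$. This differs from $-\{a,w\}$ by a term of norm $\lesssim N^{-1}\sqrt{M/N}=N^{-1}\ell^{-1}$, to which (c) applies. We have shown that
$$\mathcal LIf\approx N^{-1}I\partial f-\{a,w\}.\tag{4.6}$$

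*Step 2: the action on $\Psi f$.* On the support of $a$, all points are at distance at least $M\gg R$ from each other. So $\mathcal L$ acts separately on $\chi_x$ and on each point of $B$.

Consider first the points of $B$. After summation by parts they give $\{\sum_{i\ge2}\partial_ia,\chi\}$ and two errors. The first is a Taylor remainder of norm $\lesssim R\sqrt\ell/(NM^2)$, which is covered by (a). The second comes from $\mathcal A_+$ and has norm $\lesssim R\sqrt\ell/(NM)$. It is covered by (c), counting gaps from the side of the cluster on which the point lies.

For the cluster we have
$$\mathcal L\chi_x=\sum_k(\mathcal L^{(k)}\chi)_{x+k}+\tfrac12D_\chi(\sigma_{x+2}-\sigma_x).$$
Summed against $a$, the first term gives $\{a,\mathcal L\chi\}-\{\partial_1a,Q\chi\}$, with a remainder of norm $\lesssim R\sqrt\ell/(NM^2)$.

The second term gives the polynomial of degree $n$ with kernel $-D_\chi\sum_i\partial_i(\zeta\,\partial_if_N)$, with a remainder of norm $\lesssim\ell/(NM^2)\le N^{-2}$. By the symmetry of $f$, the kernel $(\partial_i-\partial_j)f_N$ is $O(MN^{-2})$ when $|x_i-x_j|\le2M$. Hence $\sum_i\partial_i(\zeta\,\partial_if_N)-\Delta f_N$ is $O(N^{-2})$. It is supported on sets with a gap at most $2M$. Since $|D_\chi|M\lesssim N$, its product with $D_\chi$ is covered by (b).

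As $\partial\zeta=0$, we have $\{\partial a,\chi\}=N^{-1}\Psi\partial f$. Collecting terms,
$$\mathcal L\Psi f\approx\{a,r-w\}-\{\partial_1a,(Q+1)\chi\}+N^{-1}\Psi\partial f-D_\chi N^{-2}I\Delta f .$$
In view of (4.6), it remains to bound $\{a,r\}$ and $\{\partial_1a,(Q+1)\chi\}$.

*Step 3: the two remaining terms.* Let $\alpha\in\{a,\partial_1a\}$, and put $\Xi=(\|\alpha\|+M\|\nabla\alpha\|)\,\|v\|_N$. For $\min\Lambda=0$ and $d(\Lambda)\le2^{b+5}$, define
$$V(\Lambda)=\sum_{x,B}\alpha(x,B)\,v\big((x+\Lambda)\cup B\big).$$
Then $\langle v,\{\alpha,\psi\}\rangle=\langle\psi,V\rangle$. The first gaps of $x+\Lambda$ are gaps of $(x+\Lambda)\cup B$ of bounded index. So Cauchy–Schwarz, (2.2) and (2.3) give, for $j\le b$,
$$4^{-j}\|V\mathbb 1_{\{d\le2^{j+5}\}}\|^2\lesssim\log(N/2^j)\,\Xi^2,\qquad\sum_{|\Lambda|\ge5}\frac{V(\Lambda)^2}{d(\Lambda)^2}\lesssim\Xi^2 .\tag{4.7}$$

The energy of $V$ on $\{d\le2^{b+5}\}$ is also $\lesssim\Xi^2$. Indeed, a hop of $\Lambda$ is a hop of $(x+\Lambda)\cup B$, unless it moves the leftmost point. In that case one must also shift $x$ by one. The extra term contains a discrete derivative of $\alpha$, and by (2.2) it contributes at most $CR^2\ell M^{-2}\Xi^2\lesssim\Xi^2$.

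Consequently $\sum_{j\in J}e_j(V)\lesssim\Xi^2$. Also $\max_{j\in J}|c_j(V)|\lesssim\sqrt h\,\Xi$, by (4.7) and $h\ge\log\ell$. For $\alpha=a$ we have $\Xi\lesssim N^{-1}\|v\|_N$, and (4.4) gives the right-hand side of (4.5).

For $\alpha=\partial_1a$ we have $\Xi\lesssim(NM)^{-1}\|v\|_N$. Apply Lemma 4.1 to $\chi$ and $\theta(d/2R)V$, whose energies are $\lesssim\ell$ and $\lesssim\ell\,\Xi^2$. The result is $CR\ell^{3/2}\Xi\lesssim N^{-1}\|v\|_N$. ∎

## 5. Flow of the diffusivity

Put $\kappa=2\sqrt3/\pi=2D^2$.

**Proposition 5.1.** *We have $\Gamma=\sqrt{\kappa\log2^\ell}+O(\ell^{3/8})$. Uniformly in $\ell/2\le j\le\ell-10$,*
$$\Gamma-c_j=\sqrt{\kappa\log2^j}+O(\ell^{3/8}).$$

*Proof.* Take $h=\lceil\ell^{1/4}\rceil$, $3h\le s\le\ell-10$ and $2^s\le N<2^{s+1}$. Let $\chi$ be the corrector of Section 4.3.

*Step 1: a radial average.* For $x\in\mathbb R^3$, let $\bar x$ be the mean of its coordinates, and let $\varrho(x)^2=\sum_i(x_i-\bar x)^2$. On three-point sets, $d^2/2\le\varrho^2\le2d^2/3$. In the plane orthogonal to $(1,1,1)$, the classes of three-point sets form a lattice of density $\sqrt3$ inside a sector of angle $\pi/3$. Hence, for $F\in C_c^\infty(0,\infty)$,
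$$N^{-2}\sum_{|B|=3}F(\varrho/N)=\frac\pi{\sqrt3}\int_0^\infty F(z)\,z\,dz+O(1/N).$$
Put $\omega(z)=-\frac{\sqrt3}{\pi}\theta'(z)/z$ and $\Delta\theta(z)=\theta''(z)+\theta'(z)/z$. Define
$$\gamma(N)=N^{-2}\sum_{|B|=3}\omega(\varrho/N)\,u(B),$$
so that
$$N\gamma'(N)=\frac{\sqrt3}{\pi}N^{-2}\sum_{|B|=3}(\Delta\theta)(\varrho/N)\,u(B).$$
The weights in these two sums have total mass $1+O(1/N)$ and $O(1/N)$. Since $|c_s|\lesssim\ell$,
$$|\gamma(N)-c_s|+|N\gamma'(N)|\lesssim\sqrt{e_s}+\ell/N .\tag{5.1}$$

*Step 2: a corrected test function.* Choose $\alpha\in C_c^\infty(\mathbb R)$ with $\sum_{y\in\mathbb Z}\alpha(z+y/N)=N$ for all $z$. For example, average a fixed bump of integral one over shifts in $[0,1/N]$. Let $f(x)=\theta(\varrho(x))\,\alpha(\bar x)$.

For a local function $F$, let $[F](B)=\sum_yF(B+y)$. This operation commutes with $\mathcal L$. The sums of the derivatives of $\alpha$ over these shifts vanish, so
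$$[\tilde I\partial f]=0,\qquad N^{1/2}[I\Delta f]=(\Delta\theta)(\varrho/N)\,\mathbf 1_3 .$$
For the same reason, $\phi=N^{1/2}[\tilde If]$ equals $\mathbf 1_3$ on $\{d\le1.2N\}$ and vanishes on $\{d\ge2.9N\}$. Thus $\mathcal L\phi$ is supported in $\{N\le d\le3N\}$.

The reflection $\hat u$ of $u$ solves (4.2) with $\mathcal L^*$ in place of $\mathcal L$. With $g=\pi_s\hat u$, we get
$$1=\langle\phi,w\rangle=-\langle\mathcal L\phi,\hat u\rangle=-\langle\mathcal L\phi,g\rangle .$$
Apply (4.5) to $v(B)=g(B)\,\beta(\min B/N)$, where $\beta\in C_c^\infty$ equals one on a sufficiently large fixed interval. We have $\|v\|_N^2\lesssim Ne_s$. Also $\langle v,F\rangle=\langle g,[F]\rangle$ for each function $F$ appearing in (4.5). Therefore
$$\Big|1+\frac\pi{\sqrt3}D_\chi\,N\gamma'(N)\Big|\lesssim\Theta_s\sqrt{e_s}+\ell^2/N .\tag{5.2}$$

*Step 3: integration.* Let $\mathsf D(N)=\Gamma-\gamma(N)$. By (4.1) and (5.1),
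$$|D_\chi-\mathsf D(N)|\lesssim\sum_{j=s-2h}^s\sqrt{e_j}+\ell/N .$$
So (5.2) becomes
$$\Big|N\frac{d}{dN}\mathsf D(N)^2-\kappa\Big|\lesssim\Theta_s\sqrt{e_s}+\sqrt{e_s}\sum_{j=s-2h}^s\sqrt{e_j}+\ell^3/N .$$
By (4.3), $\sum_s\Theta_s^2\lesssim h\ell+\ell\,\Gamma/h$ and $\mathsf D(2^{3h})^2\lesssim h\Gamma+1$. Integrate against $dN/N$ and use Cauchy–Schwarz. For $2^{3h}\le N\le2^{\ell-10}$ we obtain
$$|\mathsf D(N)^2-\kappa\log N|\lesssim h+h\Gamma+\sqrt{h\ell\,\Gamma}+\Gamma\sqrt{\ell/h}.\tag{5.3}$$

Since $c_j=0$ for $j>\ell+5$, (4.1) and (5.1) give $\mathsf D(2^{\ell-10})=\Gamma+O(\sqrt\Gamma+1)$. Inserting this in (5.3) shows that $\Gamma\lesssim\sqrt\ell$. The right-hand side of (5.3) is thus $O(\ell^{7/8})$.

In particular, $\mathsf D^2$ is of order $\ell$ on $[2^{\ell/2},2^{\ell-10}]$. At the right endpoint $\mathsf D$ is bounded below by a constant, so it is positive there, and by continuity on the whole interval. Take square roots, and use (5.1) with $\sqrt{e_s}\lesssim\ell^{1/4}$. ∎

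The proof controlled $\Theta_s$ only on average over $s$. We need a good corrector at every scale.

**Lemma 5.2.** *Let $K=\lceil\ell^{7/8}\rceil$. Then $\sum_{j\ge\ell-K+10}e_j\lesssim\ell^{3/8}$.*

*Proof.* Let $\chi$ be the corrector associated with $J=(\ell-2K,\ell-K]$, and let $V=u-\chi$. By (4.2),
$$\mathcal E(V)=\langle V,w+\mathcal L\chi\rangle=\langle V,r\rangle .$$
Proposition 5.1 gives $|c_j|\lesssim\ell^{3/8}$ for $j\in J$. On three-point sets, $|\chi|\le|u-c_j|+2\max_{i\in J}|c_i|$. Hence $|c_j(V)|\lesssim\ell^{3/8}$ for $j\in J$. By (4.4) and (4.1),
$$\mathcal E(V)\lesssim\ell^{3/8}+K^{-1}\sqrt{\ell\,\Gamma\,\mathcal E(V)},$$
so $\mathcal E(V)\lesssim\ell^{3/8}$. Finally, $V=u$ on $\{d\ge2^{\ell-K+1}\}$, and we apply (4.1) to $V$. ∎

From now on, given a large $N$ with $2^s\le N<2^{s+1}$, we take $\ell=s+20$ and $h=\lceil\ell^{11/24}\rceil$ in Section 4.3. We write $D_N$ for the resulting $D_\chi$. Proposition 5.1 and Lemma 5.2 give
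$$D_N\sim\sqrt{\kappa\log N},\qquad\Theta_s^2\lesssim\ell^{11/24}\lesssim\delta_N^2D_N,\qquad\text{where }\delta_N=\ell^{-1/48}.\tag{5.4}$$

## 6. Proof of the limit theorem on the line

The process now starts from $\nu$. Put $\tau=\tau_N=N^2/D_N$, and define
$$X^N_s(\varphi)=N^{-1/2}\sum_x\varphi\Big(\frac{x-s}N\Big)\sigma_x(s),\qquad Y^N_t=X^N_{t\tau}.$$
Let $Y$ be the stationary solution of $\partial_tY=\partial_y^2Y+\sqrt2\,\partial_y\mathcal W$.

### 6.1. Finite-dimensional distributions

Let $f^{(t)}$ be the translate of $f$ by $t\tau/N$ in every coordinate.

**Lemma 6.1.** *For $t$ in a bounded interval and $F\in L^2(\nu)$,*
$$\big|\langle F,P_{t\tau}If^{(t)}-Ie^{t\Delta}f\rangle\big|\lesssim\delta_N\sqrt t\,\big(\|F\|^2-\|P_{t\tau}^*F\|^2+t\|F\|^2\big)^{1/2}+\ell^{-19}\|F\|.\tag{6.1}$$

*Proof.* Let $f_s=(e^{(t-s)\Delta}f)^{(s)}$, and let $G_s$ be the function paired with $v$ in (4.5), for $f_s$. Then
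$$\frac d{ds}P_{s\tau}\tilde If_s=P_{s\tau}\big(\tau G_s+\Psi\Delta f_s\big).$$
Integrate over $s\in[0,t]$ and pair with $F$. The terms containing $\Psi$ are $\lesssim\ell^{-19}\|F\|$. Local functions form a core, so (4.5) applies to $v=P^*_{s\tau}F$ by approximation. The remaining term is therefore at most
$$CN^{-1}\Theta_s\sqrt{t\tau}\,\Big(\int_0^{t\tau}\|P_{s'}^*F\|_N^2\,ds'\Big)^{1/2},$$
where $\Theta_s$ is the constant in (5.4). Conclude with (5.4) and the energy inequality $2\int_0^T\mathcal E(P_{s'}^*F)\,ds'\le\|F\|^2-\|P_T^*F\|^2$. ∎

In particular, $P_{t\tau}If^{(t)}-Ie^{t\Delta}f\to0$ in $L^2(\nu)$. For a Schwartz function $\varphi$ on $\mathbb R$,
$$\sum_{n\ge0}i^nI\varphi^{\otimes n}=\prod_x\big(1+iN^{-1/2}\varphi(x/N)\sigma_x\big)=\exp\big(iY_0^N(\varphi)+\tfrac12\|\varphi\|^2+o(1)\big).$$
The series converges in $L^2$ uniformly in $N$, and the $o(1)$ is uniform in $\sigma$. Hence
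$$\mathbb E\big[e^{iY^N_t(\varphi)}\,\big|\,\eta_0\big]-\exp\big(iY_0^N(e^{t\Delta}\varphi)-\tfrac12\|\varphi\|^2+\tfrac12\|e^{t\Delta}\varphi\|^2\big)\longrightarrow0$$
in $L^2$, uniformly over translates of $\varphi$. The second term is the conditional characteristic function of $Y$. By the Markov property and induction, the finite-dimensional distributions of $Y^N$ converge to those of $Y$.

### 6.2. Moments of increments

Put $\xi(T)=T^{1/2}(\log(T+2))^{1/4}$ and $q=2+\frac1{100}$.

**Lemma 6.2.** *For $p\in\{4,8\}$ and all $N,T\ge1$, uniformly over the translates of a Schwartz function $\varphi$,*
$$\mathbb E\sup_{s\le T}|X_s^N(\varphi)-X_0^N(\varphi)|^p\lesssim(\xi(T)/N)^q .$$

*Proof.* For bounded $N$ the variables are bounded, so let $N$ be large. Write $T=t\tau$.

*Step 1: $t\le\ell^{-2}$.* The drift $G_s$ of $X^N_s(\varphi)$ is a polynomial of degree at most $3$. By (4.6) and (2.2), $|\langle v,G_s\rangle|\lesssim N^{-1}\sqrt\ell\,\|v\|_N$. So $\psi_s=(N^{-2}-\mathcal S)^{-1}G_s$ has degree at most $3$, and $\|\psi_s\|_N\lesssim\sqrt\ell/N$.

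We have $G_s=N^{-2}\psi_s-\mathcal S\psi_s$. Adding the Dynkin formulas for the process and for its time reversal expresses $\int\mathcal S\psi_s\,ds$ through a forward and a backward martingale. To these, and to the Dynkin martingale of $X^N(\varphi)$, we apply Burkholder's inequality
$$\mathbb E\sup|\mathcal M|^p\lesssim\mathbb E\langle\mathcal M\rangle^{p/2}+\mathbb E\sum|\Delta\mathcal M|^p .$$
The $L^p$ and $L^2$ norms are comparable on polynomials of bounded degree [Bon70]. Since $1\le T\le N^2$, we obtain
$$\Big\|\sup_{s\le T}|X^N_s(\varphi)-X^N_0(\varphi)|\Big\|_{L^p}\lesssim\frac{\sqrt{T\ell}}N\lesssim t^{1/2}\ell^{1/4}\le t^{3/8}.\tag{6.2}$$

*Step 2: $\ell^{-2}\le t\le1$.* Take $F=If$ and let $U=\|F\|^2-\|P^*_{t\tau}F\|^2$. By (6.1),
$$U\le\|F\|^2+\|If^{(t)}\|^2-2\langle F,P_{t\tau}If^{(t)}\rangle\lesssim t+\sqrt{t(U+t)} .$$
So $U\lesssim t$. Using (6.1) again, for any two symmetric Schwartz functions $f$ and $g$,
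$$\langle If,P_{t\tau}Ig^{(t)}\rangle=\langle If,Ie^{t\Delta}g\rangle+O(\delta_Nt).$$

Since $\sigma_x^2=1$, each power of $Y_0^N(\varphi)$ equals its Hermite expansion in the $I\varphi^{\otimes j}$, up to $O(1/N)$ in $L^2$. Expanding the $p$-th power of the increment therefore gives
$$\mathbb E\big(Y^N_t(\varphi)-Y^N_0(\varphi)\big)^p=\mathbb E\big(Y_t(\varphi)-Y_0(\varphi)\big)^p+O(\delta_Nt)\lesssim t^{1+1/96},$$
because $\delta_N\le t^{1/96}$.

The exponent exceeds one. So the maximal inequality of [Mór76] gives the same bound for the maximum over a grid of mesh $\ell^{-2}$ in $[0,t]$. By (6.2), the oscillations between grid points contribute at most $Ct\ell^2\cdot\ell^{-3}\lesssim t^{3/2}$.

*Step 3: conclusion.* For $t\le1$ we have obtained the bound $Ct^{1+1/96}$. For $t\ge1$, splitting into unit intervals and using stationarity gives the bound $Ct$. Both imply the claim, because
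$$t\asymp\Big(\frac{\xi(T)}N\Big)^2\Big(\frac{\log N}{\log(T+2)}\Big)^{1/2},\qquad\frac{\log N}{\log(T+2)}\lesssim1+\log^+\frac N{\xi(T)} .\qquad∎$$

**Proposition 6.3.** *For $T,W\ge1$ and $0<\delta\le1$,*
$$\mathbb P\Big(\sup_{t\le T,\ |y|\le W}|H_t(y+t)-H_0(y)|>\delta\sqrt W\Big)\lesssim\delta^{-8}\big(\xi(T)/W\big)^q .\tag{6.3}$$

*Proof.* Define the local averages
$$\bar H^n_t(y)=\sum_x\Big[\theta\Big(\frac{x-y}n\Big)-\theta\Big(\frac{x+1-y}n\Big)\Big]H_t(x).$$
Then $\bar H^1=H+O(1)$. With $\varphi=\theta-\theta(\cdot/2)\in C_c^\infty$, summation by parts gives
$$\bar H^n_t(y+t)-\bar H^{2n}_t(y+t)=\sqrt n\,X^n_t\big(\varphi(\cdot-y/n)\big).$$
The mean current vanishes. So Dynkin's formula shows that $\bar H^n_t(y+t)-\bar H^n_0(y)\to0$ in $L^2$ as $n\to\infty$, for fixed $t$ and $y$. Therefore
$$H_t(y+t)-H_0(y)=O(1)+\sum_{n=1,2,4,\dots}\sqrt n\,(X_t^n-X_0^n)\big(\varphi(\cdot-y/n)\big).\tag{6.4}$$

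The bound of Lemma 6.2 remains valid with an additional supremum over $y/n$ in a unit interval. To see this, use $\sup|g|\le\int(|g|+|g'|)$ and apply the lemma to $\varphi$ and $\varphi'$.

Consider the supremum over $t\le T$ and $|y|\le W$ of the $n$-th term of (6.4). For $n\le W$, its $L^8$ norm is $\lesssim\sqrt n\,[(W/n)(\xi(T)/n)^q]^{1/8}$. For $n>W$, its $L^4$ norm is $\lesssim\sqrt n\,(\xi(T)/n)^{q/4}$. Since $2<q<3$, both series are dominated by the terms with $n\asymp W$. Markov's inequality gives (6.3). ∎

### 6.3. Proof of Theorem 3.1

For fixed $t>0$, we have $\xi(t\tau)/N\asymp\sqrt t$ as $N\to\infty$. Since $q>2$, Lemma 6.2 and a union bound over time intervals show that $Y^N(\varphi)$ is tight, with continuous limit points. By Mitoma's criterion [Mit83] and Section 6.1, $Y^N$ converges to $Y$.

In the same way, (6.3) and Donsker's theorem at finitely many times show that
$$Z^N(t,y)=N^{-1/2}H_{t\tau}(t\tau+yN)$$
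is tight for locally uniform convergence. To identify the limit, use the decomposition (6.4) between the scales $2^{-k}N$ and $2^kN$. It shows that $Z^N(t,y)-Z^N(0,y)$ equals $Y^N_t-Y^N_0$ tested against
$$\theta(2^k(\cdot-y))-\theta(2^{-k}(\cdot-y)),$$
up to an error that vanishes in $L^2$ as $N\to\infty$ and then $k\to\infty$. The same approximation holds for the solution $Z$ of
$$\partial_tZ=\partial_y^2Z+\sqrt2\,\mathcal W\tag{6.5}$$
with Brownian initial data, whose spatial derivative is $Y$. So $Z^N$ converges to $Z$.

Finally, take $N=1/\varepsilon$. By (5.4), $s_\varepsilon(t)/\tau_N\to t\sqrt{\kappa/2}=Dt$, locally uniformly in $t$. Since $\mathcal Y_t^\varepsilon=\frac12Y^N_{s_\varepsilon(t)/\tau_N}$, the theorem follows. ∎

## 7. Proof of the limit theorem on the half-line

We use clocks indexed by all real times. By the symmetry $\sigma\mapsto-\sigma$, each upper bound on $H^+$ below has a matching lower bound.

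### 7.1. Linear barriers

For $0\le m\le1/2$, let $H^m$ be the height of the stationary process on $\mathbb Z$ with spin mean $m$, normalized by $H^m_0(0)=0$. Uniformly in $m$ and $n\ge1$,
$$\Big\|\sup_{|x|\le n,\ -n\le t\le0}\big|H^m_t(x)-mx+(m-m^3)t\big|\Big\|_{L^8}\lesssim\sqrt n .\tag{7.1}$$
Indeed, centred spatial increments over a distance $k\ge1$ have $L^8$ norm $\lesssim\sqrt k$. The same holds for time increments over a time $k$. To see this, replace $H$ by $\bar H^k$, at a cost $O(\sqrt k)$. The centred drift of $\bar H^k$ is an average of finitely dependent variables, of norm $\lesssim k^{-1/2}$, and its martingale part is $O(1)$. Chaining on the integer grid, with Poisson bounds inside unit cells, gives (7.1).

**Lemma 7.1.** *Nondegenerate stationary measures exist. For the stationary process under any of them, the variables $n^{-1/2}\sup_{0\le x\le n,\,-n\le t\le0}|H^+_t(x)|$, $n\ge1$, are tight.*

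*Proof. Step 1: the barrier.* For $m>0$, let $K_m=2+\sup_{t\le0}(-H^m_t(0))$. Applying (7.1) on dyadic time intervals gives, for $z\ge1$,
$$\mathbb P(K_m>2+z/m)\lesssim\sum_{n=2^k}\frac{n^4}{(z/m+mn)^8}\lesssim z^{-4}.\tag{7.2}$$
The height $H^m+K_m$ dominates $H^+$ at the sites $0$ and $1$, at all times $t\le0$.

Start the half-line process at time $-T$ from a law under which
$$n^{-1}\sup_{x\le n}|H^+(x)|\to0\quad\text{in probability.}\tag{7.3}$$
By (7.1), with probability tending to one as $T\to\infty$, the barrier also dominates $H^+$ on $[0,2v_0T]$ at time $-T$. Fix $n$. Lemma 2.1 and finite propagation show that, with probability tending to one,
$$H^+_t(x)\le H^m_t(x)+K_m\qquad\text{for }0\le x\le n,\ -n\le t\le0.\tag{7.4}$$

*Step 2: existence.* Start from the alternating configuration. Any weak limit point of the time-averaged laws is stationary. By (7.4) with $m=1/2$, it satisfies $\limsup_x|H^+(x)|/x\le3/4$ almost surely.

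*Step 3: every nondegenerate stationary measure $\mu$ satisfies (7.3).* Given $\delta>0$, choose $0<m<1$ and $C_0$ such that $H^+(x)\le mx+C_0$ for all $x$ with $\mu$-probability at least $1-\delta$. Start a process on $\mathbb Z$ from the product measure with spin mean $0$ on $x\le0$ and $m$ on $x>0$.

By [SSS26, Theorem 3.1], its empirical density converges on the Euler scale, uniformly on bounded time intervals, to the entropy solution. The flux $z-z^3$ is concave on $[0,1]$, so this solution is a shock of speed $1-m^2>0$. Far to the left, the height changes by $o(T)$ in time $T$, by finite propagation and (7.1) with $m=0$. Hence, in probability,
$$\sup_{t\le T,\ 0\le x\le(2v_0+1)T}\big|H_t(x)-m\big(x-(1-m^2)t\big)^+\big|=o(T).$$

Fix $\delta'>0$. For large $T$, with probability at least $1-2\delta$, the height $H+2\lceil\delta'T\rceil$ dominates $H^+$ initially on this interval, and at the sites $0$ and $1$ up to time $T$. By comparison, $H^+_T(x)\le3\delta'T$ for all $x\le(1-m^2)T$, with probability at least $1-3\delta$. Since $\mu$ is stationary and $\delta,\delta'$ are arbitrary, (7.3) follows.

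*Step 4: tightness.* We may now apply (7.4) to the stationary process, with $m=n^{-1/2}$ and $n\ge4$. The claim follows from (7.1) and (7.2). ∎

### 7.2. Nested tubes

Consider the stationary process under a nondegenerate $\mu$. The characteristic that reaches $L$ at time $0$ leaves the boundary at time $-L$. Put $y=x-t-L$, and define
$$\mathcal T(W)=\{(x,t):x\in\{0,1,\dots\},\ t\le0,\ |y|\le W\},\qquad\mathsf M(W)=\sup_{\mathcal T(W)}|H^+_t(x)| .$$
The *rim* of the tube consists of its points with $x\le1$ or $|y|\ge W-3$. By Lemma 2.1, a height on $\mathbb Z$ that uses the same clocks inside the tube, and dominates $H^+$ on the rim, dominates $H^+$ in the whole tube.

Our barriers are processes on $\mathbb Z$ started at time $t_0=-L-W$ from $\nu$, independently of the clocks, and conditioned on an event for their initial height. The additive constant is chosen so that the initial height at $y=0$ is within $O(1)$ of a prescribed value.

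**Proposition 7.2.** *Uniformly in $L\ge1$ and $W\ge1$,*
$$\mathbb P\big(\mathsf M(W)>\sqrt W\big)\lesssim\big(\xi(L+W)/W\big)^q .\tag{7.5}$$

*Proof.* We may assume that $W$ is large. Fix $A\ge1$. Let $\beta\ge\frac14$ be a continuous function, equal to $\frac14$ on $[-\frac14,\frac14]$ and to $A+1$ outside $[-\frac12,\frac12]$. Condition the barrier to start within $\frac1{10}\sqrt W$ of $\sqrt W\beta(y/W)$, for $|y|\le W$. By Donsker's theorem, this event has probability at least $c(A)>0$ for large $W$.

By (6.3), outside an event of conditional probability at most $C(A)(\xi(L+W)/W)^q$, the barrier then moves by at most $\frac1{10}\sqrt W$ at each fixed $|y|\le W$, up to time $0$. In that case it has three properties:

- it is at least $1$ throughout the tube;
- it is at least $A\sqrt W$ on the lateral part of the rim;
- it is at most $\frac12\sqrt W$ on $\mathcal T(W/4)$.

The first two make it dominate $H^+$ on the event $\{\mathsf M(W)\le A\sqrt W\}$. With the matching lower bound, we get
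$$\mathbb P\big(\mathsf M(W/4)>\sqrt{W/4}\big)\le\mathbb P\big(\mathsf M(W)>A\sqrt W\big)+C(A)\big(\xi(L+W)/W\big)^q .\tag{7.6}$$

Fix $L$, and let $W\to\infty$ and then $A\to\infty$. By Lemma 7.1, $\mathbb P(\mathsf M(W)>\sqrt W)\to0$ as $W\to\infty$. Now take $A=1$ and sum (7.6) over the widths $4W,16W,\dots$. The sum is dominated by its first term. ∎

Since $|H_0^+(L)|\le\mathsf M(W)$ for every $W$, and $q>2$, integrating (7.5) gives
$$\|H^+(L)\|_{L^{p}(\mu)}\lesssim\xi(L)^{1/2}\qquad\text{for each }2<p<q.\tag{7.7}$$

### 7.3. Proof of Theorem 3.2

Let $N=N_L$. By (5.4), $\tau_N/L\to1$. Fix $x>0$ and a large $A$, and consider the tube of width $W=AN$ ending at $xL$. By (7.5), $\mathsf M(W)\le\sqrt W$ with probability at least $1-O(A^{-q})$.

Let $\beta_0\ge0$ be a continuous function, equal to $0$ on $[-\frac12,\frac12]$ and to $2$ outside $[-\frac34,\frac34]$. Put
$$\beta(z)=2/A+\sqrt A\,\beta_0(z/A).$$
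Condition the barrier to start within $\sqrt N/A$ of $\sqrt N\beta(y/N)$, for $|y|\le W$.

For fixed $A$, the probability of this event has a positive limit, and its boundary is negligible for Brownian motion. By Section 6.3, the rescaled barrier converges locally uniformly in law to
$$e^{t\Delta}Z_0+Z^\circ(t,\cdot).$$
Here $Z_0$ is a Brownian motion with $Z_0(0)=\beta(0)$, conditioned to stay within $1/A$ of $\beta$ on $[-A,A]$. The field $Z^\circ$ is an independent solution of (6.5) started from zero. The end of the tube corresponds to the rescaled time $x+o(1)$.

We check domination on the rim. The part at the sites $0$ and $1$ is reached within time $2W+1=o(\tau_N)$ of the start. There the barrier exceeds $\sqrt N/(2A)$, with probability tending to one as $L\to\infty$. On the lateral part, the limiting barrier is $2\sqrt A$ plus a term that is tight as $A\to\infty$. So the barrier exceeds $\sqrt W$ there, with probability tending to one as $L\to\infty$ and then $A\to\infty$.

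In this double limit, the barrier therefore dominates $H^+$ in the tube with probability tending to one. Moreover, $e^{x\Delta}Z_0\to0$ locally uniformly in probability as $A\to\infty$. Thus $N^{-1/2}H^+(xL+\cdot\,N)$ is bounded above by a field converging in law to $Z^\circ(x,\cdot)$. By symmetry, it is also bounded below by such a field.

Now take distinct points $x_1,\dots,x_k$. Their tubes are disjoint for large $L$. Let each barrier use the clocks of $H^+$ inside its own tube, and its own independent clocks elsewhere. The upper barriers are then independent, and so are the lower ones. The two bounds identify the limit of every joint distribution function as that of independent fields with the laws of $Z^\circ(x_i,\cdot)$.

The covariance of $Z^\circ(x,\cdot)$ is $2\int_0^xp_{2s}(y-y')\,ds$, and the moments converge by (7.7). The limiting variance is $\sqrt{2x/\pi}$. Since $\mathcal N_L-L/2=H^+(L)/2$, we conclude that
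$$\operatorname{Var}_\mu(\mathcal N_L)\sim\tfrac14\sqrt{2/\pi}\,N_L=c_*L^{1/2}(\log L)^{1/4}.\qquad∎$$

*Proof of Corollary 3.3.* Take $L=1/\varepsilon$. Summation by parts gives
$$\sum_{x\ge1}f(\varepsilon x)\sigma_x=\sum_{x\ge1}\big(f(\varepsilon x)-f(\varepsilon x+\varepsilon)\big)H^+(x).$$
The jumps of $f$ contribute $-\sum_x[f](x)H^+(xL)+O(1)$, and Theorem 3.2 gives the stated limit for this part. The remainder equals $-\int f'(x)H^+(xL)\,dx+o(N_L^{1/2})$ in $L^2$. By Theorem 3.2,
$$N_L^{-1}\,\mathbb E\big[H^+(xL)H^+(x'L)\big]\to0\qquad\text{for }x\ne x'.$$
By (7.7) and dominated convergence, the integral is also $o(N_L^{1/2})$ in $L^2$. ∎

## References

[ABK24] S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115, 2024.

[BFLS14] G. T. Barkema, P. L. Ferrari, J. L. Lebowitz, H. Spohn. Kardar–Parisi–Zhang universality class and the anchored Toom interface. *Phys. Rev. E* 90:042116, 2014.

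[BKS85] H. van Beijeren, R. Kutner, H. Spohn. Excess noise for driven diffusive systems. *Phys. Rev. Lett.* 54:2026–2029, 1985.

[Bon70] A. Bonami. Étude des coefficients de Fourier des fonctions de $L^p(G)$. *Ann. Inst. Fourier* 20:335–402, 1970.

[CKM26] G. Cannizzaro, T. Klose, Q. Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945, 2026.

[CMT25] G. Cannizzaro, Q. Moulard, F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344, 2025.

[DLSS91] B. Derrida, J. L. Lebowitz, E. R. Speer, H. Spohn. Dynamics of an anchored Toom interface. *J. Phys. A* 24:4805–4834, 1991.

[DS92] P. Devillard, H. Spohn. Universality class of interface growth with reflection symmetry. *J. Stat. Phys.* 66:1089–1099, 1992.

[GJ13] M. Gubinelli, M. Jara. Regularization by noise and stochastic Burgers equations. *Stoch. PDE Anal. Comp.* 1:325–350, 2013.

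[LY97] C. Landim, H.-T. Yau. Fluctuation–dissipation equation of asymmetric simple exclusion processes. *Probab. Theory Related Fields* 108:321–356, 1997.

[Mit83] I. Mitoma. Tightness of probabilities on $C([0,1];\mathcal S')$ and $D([0,1];\mathcal S')$. *Ann. Probab.* 11:989–999, 1983.

[Mór76] F. Móricz. Moment inequalities and the strong laws of large numbers. *Z. Wahrsch. Verw. Gebiete* 35:299–314, 1976.

[Mou26] Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847, 2026.

[PBMH92] M. Paczuski, M. Barma, S. N. Majumdar, T. Hwa. Fluctuations of a nonequilibrium interface. *Phys. Rev. Lett.* 69:2735, 1992.

[QS23] J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* 36:251–289, 2023.

[QV13] J. Quastel, B. Valkó. Diffusivity of lattice gases. *Arch. Ration. Mech. Anal.* 210:269–320, 2013.

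[SSS26] E. Saada, F. Sau, A. Shapira. Hydrodynamic limit of the directed exclusion process. arXiv:2604.08154, 2026.

[SW23] A. Shapira, K. J. Wiese. Anchored advected interfaces, Oslo model, and roughness at depinning. *J. Stat. Mech.* 063202, 2023.

[Var95] S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. *Ann. Inst. H. Poincaré Probab. Statist.* 31:273–285, 1995.

[Yau04] H.-T. Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. *Ann. of Math.* 159:377–405, 2004.
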